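# Height Correlations in the Planar Abelian Sandpile

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the stationary Abelian sandpile on a subset of $\mathbb Z^2$, we find the scaling limit of the correlation between any number of sites carrying any prescribed heights. Each height other than the smallest contributes an explicit multiple of the logarithm of the mesh, and the remaining factor is a conformally covariant sum of determinants. Once this logarithmic part is subtracted from each height variable, all correlations are bounded on the scale appropriate to fields of dimension two, as logarithmic conformal field theory predicts. The heights are nonlocal functions of a uniform spanning tree, and we study them through the partition that the tree induces on the boundary of a disc. We prove that a symmetric local function of the tree affects the law of this partition, to leading order, only through a single number.

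## 1 Introduction

### 1.1 Height probabilities

A **height configuration** on a finite set $\Lambda\subset\mathbb Z^2$ is a function $h:\Lambda\to\{1,2,3,4\}$. Regard the vertices outside $\Lambda$ as burnt, and let $v\in\Lambda$ burn when $h(v)$ exceeds its number of unburnt neighbors. The configuration is **recurrent** if all of $\Lambda$ burns. The stationary law of the Abelian sandpile is the uniform measure on recurrent configurations [Dha90]. As $\Lambda$ increases to $\mathbb Z^2$, the probability that $h(x)=a$ has a limit $P_a$, and $P_1=2(\pi-2)/\pi^3$ [MD91, Pri94, AJ04]. We write
$$\chi_a(x)=1_{h(x)=a}-P_a .$$

Let $D$ be a bounded planar domain with smooth boundary, with Green's function $g_D(u,v)\sim-\frac1{2\pi}\log|u-v|$. For distinct $x_1,\dots,x_n\in D$ define
$$F_D(x_1,\dots,x_n)=\sum_{\mu\in\{1,2\}^n}\det\left[\frac{\partial^2 g_D}{\partial u_{\mu_i}\partial v_{\mu_j}}(x_i,x_j)\right]_{i,j=1}^n ,$$
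where on the diagonal $g_D$ is replaced by $g_D+\frac1{2\pi}\log|u-v|$. This function is **conformally covariant**: for a conformal map $f$ we have $F_D(x)=F_{f(D)}(f(x))\prod_i|f'(x_i)|^2$. (Only the trace of the matrix of mixed derivatives enters on the diagonal, and the term $\log|(f(u)-f(v))/(u-v)|$ does not contribute to it.)

Take $\Lambda=\mathbb Z^2\cap\varepsilon^{-1}D$, and let $x_i^\varepsilon$ be a lattice point nearest to $x_i/\varepsilon$. We prove

**Theorem 1.1.** *For any $n$ and any heights $a_1,\dots,a_n$, of which $m$ differ from $1$,*
$$\lim_{\varepsilon\to0}\frac{\mathbb E\prod_i\chi_{a_i}(x_i^\varepsilon)}{\varepsilon^{2n}\log^m(1/\varepsilon)}=(-\pi P_1)^n\,\alpha_{a_1}\cdots\alpha_{a_n}\,F_D(x_1,\dots,x_n),$$
*where*
$$\alpha_1=\alpha_2=1,\qquad \alpha_3=\frac{8-\pi}{2(\pi-2)},\qquad \alpha_4=-\frac{\pi+4}{2(\pi-2)} .$$

This is a consequence of our main theorem, Theorem 1.2 below. Summing over the heights, with $\bar h=\sum_a aP_a$, gives the correlations of the height itself:
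$$\lim_{\varepsilon\to0}\frac{\mathbb E\prod_i\big(h(x_i^\varepsilon)-\bar h\big)}{\varepsilon^{2n}\log^n(1/\varepsilon)}=\Big(\frac3\pi\Big)^nF_D(x_1,\dots,x_n).$$

We illustrate with small $n$. If $D$ is simply connected and has conformal radius $\varrho$ at $x_1$, then $F_D(x_1)=-1/(\pi\varrho^2)$. The theorem also holds for the infinite-volume measure, with $D=\mathbb C$. In that case $F$ vanishes for odd $n$, and with $x_{ij}=x_i-x_j$,
$$F(x_1,x_2)=-\frac1{2\pi^2|x_{12}|^4},\qquad 
F(x_1,\dots,x_4)=\frac1{4\pi^4}\left[\sum\frac1{|x_{12}x_{34}|^4}-\sum\operatorname{Re}\frac1{(x_{12}\bar x_{23}x_{34}\bar x_{41})^2}\right].$$
The first sum is over the three pairings of the points, and the second is over the three undirected $4$-cycles.

### 1.2 Logarithmic partners

Call the sites $x_1,\dots,x_n\in\Lambda$ **$r$-separated** if they are at distance at least $r\ge2$ from one another and from $\mathbb Z^2\setminus\Lambda$. Define
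$$\psi_1(x)=\chi_1(x),\qquad \psi_a(x)=\chi_a(x)-\alpha_a(\log r)\,\chi_1(x)\quad(a=2,3,4).$$

**Theorem 1.2.** *For each $n$ there is a constant $C_n$ such that, for any finite $\Lambda$, any $r$-separated sites, and any heights,*
$$\Big|\mathbb E\prod_{i=1}^n\psi_{a_i}(x_i)\Big|\le C_n\,r^{-2n}.$$

Thus $r^{2n}\,\mathbb E\prod_i\chi_{a_i}(x_i)$ is a polynomial in $\log r$ with bounded coefficients, and every logarithm comes from replacing a height variable by $\chi_1$. We do not prove that the lower coefficients converge in the scaling limit.

### 1.3 Boundary partitions

Kenyon and Wilson [KW11] showed that the probabilities of the partitions which a spanning forest induces on the boundary of a disc are polynomials in the boundary response of the disc. They obtained these polynomials by solving linear equations whose known terms are determinants. In particular, a change in the interior is felt by the partition only through its effect on the response. Sandpile heights depend on the orientation of the tree, which their theorem does not record. Theorem 1.3 below is an asymptotic statement of a similar kind for oriented trees.

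Orient the uniform spanning tree of $\mathbb Z^2$ towards infinity, and write $\mathbb P_0,\mathbb E_0$ for its law. Each vertex $u$ has a **parent** $p(u)$, and following parents gives the **branch** of $u$. Let $B(x,t)$ be the set of lattice points within distance $t$ of $x$, let $B_t=B(0,t)$, and let $\partial B_t$ consist of the vertices of $B_t$ with a neighbor outside.

The **routing** of $B_R$ sends each $u\in\partial B_R$ to the first vertex outside $B_R$ on its branch. It is the boundary partition together with an exit for each part. For a function $\Phi$ of the parents in $B_R$ set
$$\|\Phi\|_R=\mathbb E_0\big|\,\mathbb E_0[\Phi\mid\text{routing of }B_R]\,\big| .$$
We say that $\Phi$ has **radius** $\rho$ if it depends only on the parents in $B_\rho$, and that it is **invariant** if it is unchanged by the eight lattice symmetries fixing $0$. Let $H=\frac14 1_{0\text{ is a leaf}}$, which has mean $P_1$. In Section 5 we prove

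**Theorem 1.3.** *There are constants $C$ and $\beta>0$ with the following property. For each invariant $\Phi$ of radius $\rho\ge16$ there is a number $\nu(\Phi)$, with $|\nu(\Phi)|\le C\rho^2\mathbb E_0|\Phi|$, such that for $R\ge256\rho$,*
$$\|H-P_1\|_R\le CR^{-2},\qquad \big\|\Phi-\mathbb E_0\Phi-\nu(\Phi)(H-P_1)\big\|_R\le C(\rho/R)^{2+\beta}\,\mathbb E_0|\Phi| .$$

Different discs are independent given their routings, so this one-site estimate can be applied at all $n$ sites at once.

### 1.4 Logarithmic conformal field theory

Height $1$ corresponds to a local event in the tree. Majumdar and Dhar [MD91] found its two-point function, and Dürre [Dür09] proved that its $n$-point functions have a conformally covariant limit. This is the case $m=0$ of Theorem 1.1; see also [KaW15, EJ26].

The other heights are nonlocal. Their one-site probabilities were first computed by Priezzhev [Pri94]. From calculations at one site in the half-plane, Piroux and Ruelle [PiR05] and Jeng, Piroux and Ruelle [JPR06] conjectured that heights $2$, $3$ and $4$ scale to a logarithmic partner of the height-$1$ field, in a theory of central charge $-2$. The constants $\alpha_a$ go back to that work.

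Correlations between one such height and further heights equal to $1$ were computed in [PGPR10], and by Poncelet and Ruelle [PoR17], who used the groves of [KW15]. Poncelet and Ruelle single out the treatment of two or more distant heights larger than $1$ as the main remaining problem. Theorems 1.1 and 1.2 treat any number of them.

Several of our tools have earlier sources. Burning in stages comes from [Pri94, IKP94], determinants for local events from [MD91, BP93], and the zipper of Section 6 from [KW15]. Section 4 combines the counting of branch points in [BK89], the comparison of a near miss with a hit in [Sch00], and an induction on scales like the one used for arm separation in [Kes87].

## 2 Heights and spanning trees

Let $G$ be the graph obtained by identifying $\mathbb Z^2\setminus\Lambda$ to one vertex $s$, and let $\tau(G)$ be its number of spanning trees. The uniform spanning tree of $G$ is oriented towards $s$. Its local limit as $\Lambda\uparrow\mathbb Z^2$ is $\mathbb P_0$, and both can be sampled by Wilson's algorithm [Wil96, BLPS01].

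We use $\Delta f(u)=\sum_{v\sim u}(f(u)-f(v))$, and Green's functions are inverses of $\Delta$. The potential kernel $\mathfrak a$ satisfies $\Delta\mathfrak a=-\delta_0$ and $\mathfrak a(0)=0$. We use the Harnack inequality, the difference estimates for harmonic functions, and the Beurling estimate as given in [LL10]. Constants implied by $\lesssim$ and $O(\cdot)$ depend at most on $n$.

### 2.1 Sites with several parents

For a set $I$ of neighbors of a site, define $c_a(I)$ by $\sum_{I\subseteq J}c_a(I)=1_{|J|\ge5-a}$. Suppose the sites $x_1,\dots,x_n$ are pairwise nonadjacent and their neighbors lie in $\Lambda$.

Give $x_i$ an arc to every vertex of a set $I_i$ of its neighbors. Let $N(I_1,\dots,I_n)$ count the ways to choose a parent for each other vertex of $\Lambda$ so that there is no directed cycle.

**Lemma 2.1.** $\displaystyle \tau(G)\,\mathbb P\big(h(x_i)=a_i\text{ for all }i\big)=\sum_{I_1,\dots,I_n}N(I_1,\dots,I_n)\prod_ic_{a_i}(I_i).$

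*Proof.* Fix $h(x_i)=a_i$. Given an ordered partition $(U_1,\dots,U_k)$ of the sites, burn in stages. In stage $0$, burn as much as possible without burning a site. In stage $l$, declare $U_l$ burnt and do the same. Let $V_l$ be the set burnt in stage $l$, with $s\in V_0$ and $U_l\subseteq V_l$.

Call the partition legal if the $V_l$ cover $G$ and each $x_i\in U_l$ has at least $5-a_i$ neighbors in $V_0\cup\dots\cup V_{l-1}$. Then
$$1_{h\text{ recurrent}}=\sum_{(U_1,\dots,U_k)}(-1)^{n-k}\,1_{\text{legal}}. \tag{2.1}$$
This follows by induction on $n$. The outcome of burning does not depend on its order, and the signs $(-1)^{|U_1|-1}$ of the nonempty sets of sites that can burn after stage $0$ add up to $1$, unless there are no such sites.

Now fix the partition and the sets $V_l$. Subtract from each height in $V_l$ the number of neighbors in later sets. The stages produce the given sets exactly when, for every $l$, the result is recurrent for the graph induced on $V_l$ with sink $U_l$ (sink $s$ if $l=0$). On any graph, recurrent configurations and spanning trees are equal in number [MD92]. So the configurations in question are equinumerous with the forests rooted at $s,x_1,\dots,x_n$ in which $V_l$ is the union of the trees rooted in $U_l$, and $V_0$ is the tree of $s$.

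Sum (2.1) over $h$ in this way, and expand each condition on the neighbors of $x_i$ using $c_{a_i}$. For a fixed forest and fixed $I_1,\dots,I_n$, what remains is the signed count of ordered partitions in which each $I_i$ lies in the trees of $s$ and of earlier blocks. By the argument for (2.1), this count is $1$ if there is no directed cycle and $0$ otherwise. ∎

### 2.2 Truncation

Let $J^t(x)$ be the set of neighbors of $x$ whose branch does not reach $x$ before leaving $B(x,t)$. It contains $p(x)$. Define
$$\Theta_a^t(x)=\frac{1_{|J^t(x)|\ge5-a}}{|J^t(x)|}.$$
At $x=0$ this is invariant and has radius $t$, and $\Theta_1^t=H$.

Let $\mathcal A(x,t)$ be the **three-arm event** that both of the following hold:

1. some directed path in $B(x,t)$ leads from $\partial B(x,t)$ to $x$;
2. the branches of $x$ and of some neighbor of $x$, stopped on leaving $B(x,t)$, are disjoint in $B(x,t)$.

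This event decreases with $t$. If $J^{2t}(x)\ne J^t(x)$, then the branch of some neighbor leaves $B(x,t)$ and later reaches $x$. Hence
$$|\Theta_a^{2t}(x)-\Theta_a^t(x)|\le1_{\mathcal A(x,t)}. \tag{2.2}$$

**Lemma 2.2.** *Suppose that the balls $B(x_i,R)$ are disjoint subsets of $\Lambda$ and that $2\le t\le R$. Then*
$$\mathbb P\big(h(x_i)=a_i\text{ for all }i\big)=\sum_{S\subseteq\{1,\dots,n\}}\mathbb E\Big[X_S\prod_{j\notin S}\Theta^t_{a_j}(x_j)\Big],$$
*where $X_\varnothing=1$ and $X_S$ is a function of the tree defined using only the sites and heights indexed by $S$. Moreover:*

*(a) $|X_S|\lesssim\prod_{i\in S}1_{\mathcal A(x_i,t)}$, and $X_S=0$ if $a_i=1$ for some $i\in S$.*

*(b) $X_S$ is determined by the routings of the balls $B(x_j,R)$, $j\notin S$, and the parents outside these balls.*

*Proof.* In Lemma 2.1, choose one element of each $I_i$ uniformly to be the parent of $x_i$. Let $Y(S)$ be the indicator that the tree remains acyclic when arcs from $x_i$ to all of $I_i$ are added for $i\in S$. Put
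$$w_i=\frac{c_{a_i}(I_i)}{|I_i|}\,1_{p(x_i)\in I_i\subseteq J^t(x_i)} .$$
Since acyclicity forces $I_i\subseteq J^t(x_i)$, the probability equals $\mathbb E\sum_{I_1,\dots,I_n}Y(\{1,\dots,n\})\prod_iw_i$.

We have $\sum_{I_i}w_i=\Theta^t_{a_i}(x_i)$. Indeed, the left side is the same for each possible parent in $J^t(x_i)$, and its sum over these parents is $1_{|J^t(x_i)|\ge5-a_i}$. Möbius inversion now gives the formula, with
$$X_S=\sum_{(I_i)_{i\in S}}\ \prod_{i\in S}w_i\ \sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,Y(S').$$
Property (b) holds because $Y(S')$ depends only on where branches lead.

For (a), suppose that $I_i\subseteq J^t(x_i)$ and that $\mathcal A(x_i,t)$ fails. If condition 1 fails, no cycle passes through $x_i$. If condition 2 fails, the branch of each $z\in I_i$ merges inside the ball with the branch of $x_i$, so a cycle using the arc $x_i\to z$ can be rerouted through $p(x_i)$. In either case $Y(S'\cup\{i\})=Y(S')$ for all $S'$, and the alternating sum vanishes. Finally, if $a_i=1$ and $w_i\neq0$, then $x_i$ is a leaf and condition 1 fails. ∎

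## 3 The response of a local function

A **wiring** $w$ of $B_d$ redirects each vertex outside $B_d$ and adjacent to it, either to a vertex of $\partial B_d$ or to $s$. It need not be planar. Let $\mathbb P_w$ be the uniform measure on the choices of parents in $B_d$ that have no cycle after redirection; we assume that such choices exist. If we condition a uniform spanning tree on all parents outside $B_d$, the law inside is of this form.

**Proposition 3.1.** *Let $\rho\ge16$ and $d\ge128\rho$, and let $w$ be a wiring of $B_d$.*

*(a) Every assignment $\xi$ of parents to $B_\rho$ satisfies $\mathbb P_w(\xi)\lesssim\mathbb P_0(\xi)$.*

*(b) For invariant $\Phi$ of radius $\rho$,*
$$\mathbb E_w\Phi=\mathbb E_0\Phi+\kappa_w\lambda(\Phi)+O\big((\rho/d)^3\,\mathbb E_0|\Phi|\big).$$
*Here $\kappa_w=O(d^{-2})$ does not depend on $\Phi$, and $\lambda(\Phi)=O(\rho^2\mathbb E_0|\Phi|)$ does not depend on $w$ or $d$.*

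Part (a) has the following consequence. If $U\ge0$ depends on the parents in $B(x,\rho)$, and $V\ge0$ depends on finitely many parents outside $B(x,128\rho)\subseteq\Lambda$, then
$$\mathbb E[UV]\lesssim\mathbb E_0[U]\,\mathbb E[V]. \tag{3.1}$$
Passing to the limit, the same holds for $\mathbb P_0$.

### 3.1 The Green's function of a wiring

Let $\Gamma$ be the Green's function of random walk in $B_d$, redirected by $w$ and killed at $s$. Set
$$k(u,v)=\Gamma(u,v)+\mathfrak a(u-v)-\Gamma(0,v)-\mathfrak a(v).$$
This function is harmonic in each variable away from $\partial B_d$, and $k(0,v)=0$.

**Lemma 3.2.** $|k(u,v)|\lesssim1$ *for $u,v\in B_{d/4}$.*

*Proof.* Write $\Gamma(u,v)=\Gamma_d(u,v)+f(u)$, where $\Gamma_d$ is the Dirichlet Green's function of $B_d$. The function $\Gamma_d(u,v)+\mathfrak a(u-v)$ is an average of $\mathfrak a(u-z)$ over exit points $z$, so its oscillation in $u\in B_{d/4}$ is $O(1)$.

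Let $M$ be the maximum of $\Gamma(\cdot,v)$ on $\partial B_{d/2}$. A redirected walk must pass through $\partial B_{d/2}$ to reach $v$. So $M-f$ is nonnegative, and it is harmonic in $B_d$. At the maximizing vertex it equals $\Gamma_d(\cdot,v)=O(1)$. By Harnack's inequality it is $O(1)$ throughout $B_{d/2}$. ∎

### 3.2 Expansion of the determinant

Fix an acyclic assignment $\xi$ on $B_\rho$, and let $\nabla_\xi f(u)=f(u)-f(p(u))$ for $u\in B_\rho$. For a kernel, $\nabla_\xi$ acts on the first variable. Prescribing the parent of $u$ replaces row $u$ of the Laplacian by $\delta_u-\delta_{p(u)}$. The directed matrix-tree theorem [Cha82] therefore gives
$$\mathbb P_w(\xi)=\det(A+\nabla_\xi k),\qquad \mathbb P_0(\xi)=\det A, \tag{3.2}$$
where the matrices are indexed by $B_\rho$ and $A(u,v)=\mathfrak a(p(u)-v)-\mathfrak a(u-v)$. The second formula is the limit of the first. Every acyclic $\xi$ has positive probability under $\mathbb P_0$, so we may define
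$$Q_\xi(f,g)=g^{T}A^{-1}\nabla_\xi f .$$

**Lemma 3.3.** *If $f$ and $g$ are harmonic and bounded by $1$ in $B_{4\rho}$, then $|Q_\xi(f,g)|\lesssim1$.*

*Proof.* Let $c=A^{-1}\nabla_\xi f$ and $\varphi=\sum_vc(v)\,\mathfrak a(\cdot-v)$. Changing the sign of $f$ if necessary, assume $\sum_vc(v)\ge0$. Let $m$ be the minimum of $\varphi$ on $\partial B_{2\rho}$.

Outside $B_{2\rho}$ the function $\varphi$ is harmonic and bounded below, so $\varphi\ge m$ there by recurrence. Inside, $f+\varphi$ is harmonic off $B_\rho$ and satisfies $\nabla_\xi(f+\varphi)=0$. It therefore obeys the minimum principle, which gives $\varphi\ge m-2$.

Thus $\varphi-m+2$ is nonnegative, harmonic off $B_\rho$, and equal to $2$ at a point of $\partial B_{2\rho}$. By Harnack's inequality, $|\varphi-m|\lesssim1$ for $\frac32\rho\le|u|\le\frac72\rho$.

Let $\zeta$ be a smooth cutoff equal to $1$ on $B_{2\rho}$ and to $0$ off $B_{3\rho}$. Since $c=-\Delta\varphi$,
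$$Q_\xi(f,g)=-\sum_u(\varphi(u)-m)\,\Delta(\zeta g)(u).$$
The function $\Delta(\zeta g)$ is $O(\rho^{-2})$ and is supported in the above annulus. ∎

*Proof of Proposition 3.1.* Consider a kernel harmonic in each variable and bounded by $b$ on $B_{8\rho}^2$. Representing it by the Poisson kernel in both variables, we can write it as $\sum_if_i(u)g_i(v)$, with $f_i,g_i$ harmonic and $\sum_i\|f_i\|\,\|g_i\|\lesssim b$ in the supremum norm on $B_{4\rho}$. So $Q_\xi$ extends linearly to such kernels, with norm $O(1)$.

Write $k(u,v)=k(u,0)+(k(u,v)-k(u,0))$. By Lemma 3.2 and the difference estimates, on $B_{8\rho}^2$ the first term is a single product of size $O(\rho/d)$, and the second is $O(\rho^2/d^2)$. Decompose the second term as above. Then (3.2) gives
$$\frac{\mathbb P_w(\xi)}{\mathbb P_0(\xi)}=\sum_{q\ge0}\frac1{q!}\sum_{i_1,\dots,i_q}\det\big[Q_\xi(f_{i_j},g_{i_l})\big]_{j,l=1}^q .$$
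A nonzero determinant uses the first product at most once. By Lemma 3.3 and Hadamard's inequality, the terms with $q\geq2$ add up to $O(\rho^3/d^3)$. Hence
$$\mathbb P_w(\xi)=\mathbb P_0(\xi)\big(1+Q_\xi(k)+O(\rho^3/d^3)\big),$$
which proves (a).

On $B_{8\rho}^2$, the kernel $k$ differs by $O(\rho^3/d^3)$ from its Taylor polynomial of total degree two, formed with central differences. This polynomial is harmonic in each variable and vanishes at $u=0$. Since $\Phi$ is invariant, in $\mathbb E_0[\Phi\,Q_\xi(\cdot)]$ we may average the polynomial over the lattice symmetries. The average is $\kappa_w\,u\cdot v$ with $\kappa_w=O(d^{-2})$. Part (b) follows with $\lambda(\Phi)=\mathbb E_0[\Phi\,Q_\xi(u\cdot v)]$. ∎

## 4 Arm estimates

In this section we work with $\mathbb P_0$.

An **inward crossing** of the annulus $(d,R)$ is a directed path in $B_R$ from $\partial B_R$ to its first vertex in $B_d$. An **outward crossing** is a directed path avoiding $B_d$, from a neighbor of $B_d$ to its first vertex outside $B_R$. Let $\mathcal B(d,R)$ be the event that there are two vertex-disjoint inward crossings and two vertex-disjoint outward crossings. It depends on the parents in $B_R\setminus B_d$, and it implies the same event for any subannulus.

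### 4.1 Regular vertices

Call $u$ **$(R,\delta)$-irregular** if it lies on a tree path with both ends outside $B(u,R/100)$, and some vertex of $B(u,\delta R)$ is not joined to $u$ by a tree path inside $B(u,R/100)$.

We use the following theorem of Schramm [Sch00, §10]. In every subsequential scaling limit of the uniform spanning tree of $\mathbb Z^2$, almost surely the trunk and the dual trunk are disjoint. Here the trunk is the union of the tree paths with their endpoints removed.

**Lemma 4.1.** *The probability that $B_{10R}$ contains an $(R,\delta)$-irregular vertex is at most $\epsilon(\delta)$, where $\epsilon(\delta)\to0$ as $\delta\to0$, uniformly in $R$.*

*Proof.* If $u$ is irregular, then $\delta R\ge1$, and two components of the tree restricted to $B(u,R/100)$ are adjacent within $B(u,\delta R)$. They are separated by a path of the dual tree. This path passes within $2\delta R$ of $u$ and runs to the boundary of the ball in both directions. If the lemma failed, the two trunks would meet with positive probability in some subsequential limit. ∎

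If a vertex $u$ in the middle of a crossing is not irregular, then the branches of all vertices of $B(u,\delta R)$ join that crossing inside $B(u,R/100)$. We call these vertices **sources** of the crossing.

Let $m(v_1,v_2)$ be the first common vertex of the branches of $v_1$ and $v_2$. Let $\mathcal Q(v_1,v_2)$ be any translation-covariant family of events, which may involve the walks of Wilson's algorithm. Summing first with $v_2-v_1$ fixed gives
$$\sum_{v_1,v_2\in B_R}\mathbb P_0\big(m(v_1,v_2)\in B_d,\ \mathcal Q(v_1,v_2)\big)\lesssim R^2\,|B_d|\,\sup\mathbb P_0(\mathcal Q). \tag{4.1}$$

### 4.2 Four arms

**Lemma 4.2.** *For some $\beta\in(0,1)$ and all $16\le d<R$, we have $\mathbb P_0(\mathcal B(d,R))\lesssim(d/R)^{2+\beta}$.*

*Proof.* Let $M=R/d$ be large and put $t=\sqrt{dR}$. Terms $o(1)$ tend to zero as $M\to\infty$, uniformly in $d$.

*Step 1: three given branches.* Take $v_1,v_2\in B_R\setminus B_{R/4}$ and $v_3\in B_{5d}$. Let $K$ be the branch of $v_1$, and let $K'$ be the branch of $v_2$ up to $K$. Let $\mathcal E(v_1,v_2,v_3)$ be the event that $K$ meets $B_d$, that $K'$ reaches $B_d$ before $K$, and that one of the following holds:

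1. the branch of $v_3$ leaves $B_t$ before meeting $K\cup K'$;
2. $K\cup K'$ contains two disjoint outward crossings of $(t,R)$.

Run Wilson's algorithm from $v_1,v_2,v_3$ in this order. Let $\mathcal F$ be the event that $K$ meets $B_d$ and that the walk from $v_2$ reaches $B_d$, at time $\sigma$, before hitting $K$. Then $\mathcal E\subseteq\mathcal F$.

On $\mathcal F$, the Beurling estimate bounds the conditional probability of alternative 1 by $O((d/t)^{1/2})$. The same bound holds for the probability that the walk from $v_2$ leaves $B_t$ after time $\sigma$ and before hitting $K$.

If that walk does not leave $B_t$, then each outward crossing in alternative 2 lies entirely in $K$ or entirely in $K'$. So one of two things has happened, and both are determined by $K$ and the walk up to time $\sigma$:

- $K$ contains both crossings. Then the start of the first one is $(R,3t/R)$-irregular.
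- Before time $\sigma$, the walk visited $B_{t+1}$ and then left $B_R$.

Each of these implies the translation-covariant event $\mathcal Q(v_1,v_2)$ that either $B(v_1,10R)$ contains an $(R,3t/R)$-irregular vertex, or the walk from $v_2$, after first coming within $3t$ of $K$, travels a distance $R/3$ without hitting $K$. By Lemma 4.1 and the Beurling estimate, $\mathbb P_0(\mathcal Q)=o(1)$.

Given $K$ and the walk up to time $\sigma$, on $\mathcal F$ the walk goes on to hit $K$ within $B_{2d}$ with probability bounded below. Therefore
$$\mathbb P_0(\mathcal E)\lesssim(d/t)^{1/2}\,\mathbb P_0\big(m(v_1,v_2)\in B_{2d}\big)+\mathbb P_0\big(m(v_1,v_2)\in B_{2d},\ \mathcal Q\big).$$
By (4.1),
$$\sum_{v_1,v_2,v_3}\mathbb P_0(\mathcal E)=o(1)\,R^2d^4. \tag{4.2}$$

*Step 2: many triples.* Suppose that $\mathcal B(d,R)$ occurs, that no vertex of $B_{R/2}\setminus B_{R/4}$ is $(R,\delta)$-irregular, and that no vertex of $B_{5d}$ is $(d,\delta)$-irregular. Each inward crossing then has $\gtrsim\delta^2R^2$ sources near radius $R/3$. Each outward crossing has $\gtrsim\delta^2d^2$ sources near radius $4d$.

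The continuations of the two inward crossings cannot each contain the endpoint of the other, since there are no cycles. Take $v_1$ to be a source of one whose continuation avoids the other endpoint, and take $v_2$ to be a source of the other. Then $K$ meets $B_d$, and $K'$ reaches $B_d$ before $K$.

If alternative 2 fails, then for one of the outward crossings, the part after its last visit to $B_t$ does not start in $K\cup K'$. Alternative 1 then holds for all of its sources. So $\mathcal E$ holds for $\gtrsim\delta^6R^4d^2$ triples. By (4.2), the situation of this step has probability at most $\delta^{-6}o(1)M^{-2}$.

*Step 3: irregular configurations.* If there is an irregular vertex at the outer scale, apply (3.1) to this event and $\mathcal B(d,R/1000)$. If there is one at the inner scale, apply (3.1) to this event and $\mathcal B(1000d,R)$. With $q(M)=\sup_{d\ge16}M^2\,\mathbb P_0(\mathcal B(d,Md))$ we obtain
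$$q(M)\le\delta^{-6}o(1)+C\epsilon(\delta)\,q(M/1000).$$
Fix $\delta$ so that $C\epsilon(\delta)\le\frac12$. Then $q(M)\to0$.

Finally, apply (3.1) to successive annuli $(d_i,Md_i)$ with $d_{i+1}=128Md_i$. Each contributes a factor at most $Cq(M)M^{-2}$. For a large fixed $M$ this is less than $\frac12(128M)^{-2}$, which gives the lemma. ∎

### 4.3 Three arms

**Lemma 4.3.** $\mathbb P_0(\mathcal A(0,R))\lesssim R^{-2}$.

*Proof.* Fix small $\delta,\eta>0$. Suppose that $\mathcal A(0,R)$ occurs, that $\mathcal B(\eta R,R)$ fails, and that $B_{R/2}\setminus B_{R/4}$ has no $(R,\delta)$-irregular vertex. Let $v$ be one of the $\gtrsim\delta^2R^2$ sources of the path leading to $0$, and let $K$ be its branch.

The neighbor $z$ in condition 2 of $\mathcal A$ has a branch that leaves $B_{\eta R}$ before meeting $K$. Otherwise it would meet $K$ at a point of $B_{\eta R}$ that $K$ visits after passing through $0$ and leaving $B_R$. A single branch would then cross $(\eta R,R)$ inward, outward, inward and outward.

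Let $\Gamma_K$ be the Green's function of the walk killed on $K$. Apply optional stopping to a smooth function that equals $0$ on $B_{\eta R/2}$ and $1$ off $B_{\eta R}$. This gives
$$\mathbb P_z(\text{the walk leaves }B_{\eta R}\text{ before hitting }K)\lesssim(\eta R)^{-2}\sum_{v'\in B_{\eta R}}\Gamma_K(v',z).$$
When $0\in K$, the quantity $\Gamma_K(v',z)$ is the probability that the walk from $v'$ first hits $K$ by the step $z\to0$, in which case $m(v,v')=0$. By (4.1), the situation above has probability at most
$$C(\delta R)^{-2}(\eta R)^{-2}\sum_{v,v'\in B_R}\mathbb P_0(m(v,v')=0)\le C(\delta\eta R)^{-2}.$$

Let $b(R)=R^2\,\mathbb P_0(\mathcal A(0,R))$. We bound the excluded cases by (3.1) and Lemmas 4.1 and 4.2, and obtain for large $R$
$$b(R)\le C(\delta\eta)^{-2}+C\epsilon(\delta)\,b(R/1000)+C\eta^\beta\,b(\eta R/128).$$
If $\delta$ and $\eta$ are small enough, the last two coefficients add up to less than $1$, so $b$ is bounded. ∎

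## 5 Routings

### 5.1 The last scale with four arms

Given the routing of $B_R$, the parents in $B_R$ are uniform among the acyclic assignments with that routing, whatever the parents outside may be. The next lemma identifies the law in a smaller ball when four arms are absent.

**Lemma 5.1.** *Condition on the routing of $B_R$ and on the parents in $B_R\setminus B_d$. If $\mathcal B(d,R)$ fails, then the law of the parents in $B_d$ is $\mathbb P_w$ for some wiring $w$.*

*Proof.* Follow the branch of each outer neighbor $z$ of $B_d$. If it enters $B_d$ before leaving $B_R$, redirect $z$ to the entry vertex. Otherwise it is an outward crossing, with some endpoint $o(z)$.

Two crossings in the same direction that intersect have the same endpoint. So either all outward crossings have a common endpoint, or all inward crossings do.

If there is no inward crossing, or if all $o(z)$ coincide, then the parents in the annulus determine the routing. In this case redirect the remaining $z$ to $s$.

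Otherwise all inward crossings end at one vertex $e\in\partial B_d$. Given the annulus, specifying the routing is equivalent to specifying the vertex $o$ at which the branch of $e$ leaves $B_R$. Redirect $z$ to $s$ if $o(z)=o$, and to $e$ if not. An assignment is acyclic for this wiring exactly when it has no cycle in $B_R$ and the branch of $e$ exits at $o$. ∎

*Proof of Theorem 1.3.* Proposition 6.1 below, whose proof is independent of this section, shows that at the center of $\Lambda=B_d$ the quantity $\mathbb EH-P_1$ has exact order $d^{-2}$. By Proposition 3.1(b), it follows that $\lambda(H)\ne0$. Put
$$\nu(\Phi)=\lambda(\Phi)/\lambda(H),\qquad \Psi=\Phi-\mathbb E_0\Phi-\nu(\Phi)(H-P_1).$$

Reveal the routing, and then reveal the parents from the outside in. Stop at the first radius $d^*$ among $R/2,R/4,\dots$ for which $\mathcal B(d^*,R)$ fails, setting $d^*=0$ if there is none above $16$. By Lemma 4.2,
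$$\mathbb P_0(d^*\le d)\lesssim(d/R)^{2+\beta}\qquad(d\ge16).$$
Write $\mathbb E^*$ for expectation given what has been revealed. Lemma 5.1 and Proposition 3.1 give
$$|\mathbb E^*(H-P_1)|\lesssim(1+d^*)^{-2},\qquad\text{and}\qquad|\mathbb E^*\Psi|\lesssim(\rho/d^*)^3\,\mathbb E_0|\Phi|\ \text{ if }d^*\ge128\rho .$$
In the second bound the terms containing $\kappa_w$ have cancelled.

Summing over the possible values of $d^*$ gives $\|H-P_1\|_R\lesssim R^{-2}$. Since $\beta<1$, the values $d^*\ge128\rho$ contribute $O((\rho/R)^{2+\beta}\mathbb E_0|\Phi|)$ to $\|\Psi\|_R$.

The event $d^*<128\rho$ implies $\mathcal B(d,R)$ for some $d\in[128\rho,256\rho)$. By (3.1), the contribution of $\Phi-\mathbb E_0\Phi$ on this event obeys the same bound. The contribution of $\nu(\Phi)(H-P_1)$ is at most a constant times
$$\rho^2\,\mathbb E_0|\Phi|\sum_{d}d^{-2}(d/R)^{2+\beta}\lesssim(\rho/R)^{2+\beta}\,\mathbb E_0|\Phi| ,$$
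where $d$ runs over the powers of two from $16$ to $256\rho$. ∎

### 5.2 Several sites

Let $t\ge16$ be a power of two and let $R=256t$. Decompose $\Theta_a^t=\sum_\rho\Phi_\rho$ over $\rho=16,32,\dots,t$, where $\Phi_{16}=\Theta_a^{16}$ and $\Phi_\rho=\Theta_a^\rho-\Theta_a^{\rho/2}$ for $\rho>16$. By (2.2) and Lemma 4.3, $\mathbb E_0|\Phi_\rho|\lesssim\rho^{-2}$. By Lemma 2.2 with $n=1$, $P_a=\mathbb E_0\Theta_a^t+O(t^{-2})$.

Define $\nu_a(t)=\sum_\rho\nu(\Phi_\rho)$. Theorem 1.3 gives
$$\big\|\Theta_a^t-P_a-\nu_a(t)(H-P_1)\big\|_R\lesssim t^{-2}+\sum_\rho\rho^{-2}(\rho/R)^{2+\beta}\lesssim R^{-2}. \tag{5.1}$$

**Proposition 5.2.** *For large $r$, let $R=256t$ be the largest power of two not exceeding $r/200$. Then Theorem 1.2 holds with $\nu_a(t)$ in place of $\alpha_a\log r$.*

*Proof.* Expand the product and apply Lemma 2.2 to each term. Terms with height $1$ at a site of $S$ vanish, so the coefficients $\nu_a(t)$ occur only at sites outside $S$. Collecting terms gives
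$$\sum_S\mathbb E\Big[X_S\prod_{j\notin S}\Psi_j\Big].$$
Here $\Psi_j$ is the translate to $x_j$ of $H-P_1$ if $a_j=1$, and of the function in (5.1) otherwise.

Condition on the routings of the balls $B(x_j,R)$, $j\notin S$, and on the parents outside them. This determines $X_S$ and makes the interiors of the balls independent. So each $\Psi_j$ may be replaced by its conditional expectation given the routing of its own ball, which is a function of the parents in that ball.

Now take absolute values, use Lemma 2.2(a), and apply (3.1) to one ball at a time. The term indexed by $S$ is at most a constant times
$$\prod_{i\in S}\mathbb P_0(\mathcal A(0,t))\prod_{j\notin S}\|\Psi_j\|_R\lesssim r^{-2n}.\qquad∎$$

## 6 The coefficients

It remains to find the correlations of height $1$ and to show that $\nu_a(t)=\alpha_a\log t+O(1)$.

### 6.1 Height one

The following calculation is essentially that of [MD91, Dür09]. We include it to fix the constants.

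**Proposition 6.1.** *Theorem 1.1 holds when all $a_i=1$.*

*Proof.* By Lemma 2.2, the probability that all the heights equal $1$ is $\tau(G-\{x_1,\dots,x_n\})/\tau(G)$. Eliminating $x_i$ from the Laplacian gives a factor $4$. It also replaces the star at $x_i$ by the orthogonal projection $\Pi_i$ onto the mean-zero functions on the four neighbors. The ratio is therefore $4^{-n}\det(I-\Pi\Gamma\Pi)$, where $\Gamma$ is the Green's function of $G$ and $\Pi=\bigoplus\Pi_i$.

We have $\mathfrak a(1,1)=1/\pi$ and $\mathfrak a(2,0)=1-2/\pi$. So in the plane, $\Pi_i\Gamma\Pi_i$ has eigenvalue $\gamma_1=1-2/\pi$ on the two dipole vectors $(\delta_{e}-\delta_{-e})/\sqrt2$, and eigenvalue $\gamma_2=4/\pi-1$ on the alternating vector. This gives $P_1=\frac14(1-\gamma_1)^2(1-\gamma_2)$.

Factor out these plane values, and expand the determinant in principal minors. In the centered product, only minors containing an index from every site survive. The discrete Green's function and its differences converge locally to $g_D$ and its derivatives, and likewise for the regular part. So a dipole index contributes order $\varepsilon^2$, and an alternating index contributes order $\varepsilon^4$. The leading minors have one dipole index per site, and their entries are $-\frac{2}{1-\gamma_1}\varepsilon^2=-\pi\varepsilon^2$ times the mixed derivatives of $g_D$, up to $o(\varepsilon^2)$. ∎

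### 6.2 Groves on four nodes

From now on $\Lambda=B_r$ and the site is $0$. By symmetry, the matrix of mixed central differences of $\Gamma(u,v)+\mathfrak a(u-v)$ at $(0,0)$ is $\kappa I$, and $\kappa\sim-1/(2\pi r^2)$. For a quantity $X$ depending on $r$, write $\delta X$ for $X$ minus its limit as $r\to\infty$. The preceding proof gives
$$\delta\,\mathbb P(h(0)=1)=-2\pi P_1\kappa+O(r^{-3}). \tag{6.1}$$

Let $n_j$ be the number of forests rooted at $s$ and $0$ in which exactly $j$ neighbors of $0$ lie in the tree of $s$, divided by $\tau(G)$. Lemma 2.1 says that $\mathbb P(h(0)=a)=\sum_{j\ge5-a}n_j$. We solve for these quantities using the absence of crossing partitions, a fact also used in [KW11].

Let $G'=G-0$, and call the neighbors $z_1,\dots,z_4$ of $0$, in counterclockwise order, its **nodes**. We denote them by their indices. Write $Z[\cdot]$ for the number of spanning forests of $G'$ with one tree for each indicated part, divided by $\tau(G)$. Nodes that are not listed may lie in any tree. Write $X\equiv Y$ if $X-Y$ is the expectation of an invariant function of bounded radius. By Proposition 3.1 this implies $\delta X=\delta Y+O(r^{-2})$.

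**Forests with two trees.** Let $f_k$ be the weight of those in which the tree not containing $s$ has exactly $k$ nodes. By planarity these nodes are consecutive. Now $Z[i|js]$ is the probability that $z_i$ is the only child of $0$ and $z_j$ is its parent. Summing over adjacent pairs and over opposite pairs gives
$$2(f_1+f_2+f_3)\equiv0,\qquad f_1+2f_2+f_3\equiv0 .$$
By planarity and symmetry, $f_3=4Z[13|2s]$. Thus $f_2\equiv0$ and
$$n_3=f_1\equiv-4Z[13|2s]. \tag{6.2}$$

**Forests with three trees.** Let $\{i,j,k,l\}=\{1,2,3,4\}$. We have $n_2=2f_2+\sum_{i<j}Z[i|j|kls]$. The probability that the children of $0$ are exactly $z_i,z_j$ and that its parent is $z_l$ is
$$Z[i|j|kls]+Z[ik|j|ls]+Z[i|jk|ls].$$
Let $b$ and $b'$ be the values of $Z[ik|j|ls]$ when $i,k$ are adjacent and opposite, respectively. Summing over the twelve choices of $\{i,j\}$ and $l$ gives $n_2\equiv-8b-4b'$.

Let $G''$ be $G'$ with nodes $3$ and $4$ identified to a node $*$, and define $Z''$ accordingly. Splitting $*$ again shows that $Z''[12|{*}s]=2b$ and $Z''[2{*}|1s]=b+b'$. Hence
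$$n_2\equiv-2Z''[12|{*}s]-4Z''[2{*}|1s]. \tag{6.3}$$

### 6.3 The zipper

Let $G^\circ$ be $G'$ or $G''$, with Green's function $\Gamma^\circ$ and forest weights $Z^\circ$. Let $y_0,y_1,y_2$ be three nodes in counterclockwise order on the face at the origin, and put $\phi_i=\Gamma^\circ(y_i,\cdot)-\Gamma^\circ(y_0,\cdot)$ for $i=1,2$.

Choose a dual path, the **zipper**, that leaves this face between $y_2$ and $y_0$ and ends at a face incident to $s$. Outside a bounded set, let it cross the edges from $(t,0)$ to $(t,1)$ with $t>0$. Orient each crossed edge $uv$ from the right of the zipper to its left.

**Lemma 6.2.** $\displaystyle Z^\circ[y_0y_2|y_1s]=\frac{\tau(G^\circ)}{\tau(G)}\sum_{uv}\big(\phi_1(u)\phi_2(v)-\phi_1(v)\phi_2(u)\big).$

*Proof.* By the all-minors matrix-tree theorem [Cha82],
$$\tau(G^\circ)\big(\Gamma^\circ(y,u)\Gamma^\circ(y',v)-\Gamma^\circ(y,v)\Gamma^\circ(y',u)\big)$$
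counts the two-tree forests in which $y$ and $y'$ are joined to each other but not to $s$, weighted by the signed passage of the path from $y$ to $y'$ through $uv$. Add this over the zipper and over $(y,y')=(y_0,y_1),(y_1,y_2),(y_2,y_0)$. After division by $\tau(G)$, the result is the right side of the lemma.

If all three nodes lie in the tree not containing $s$, the three paths cancel. Suppose exactly two do. Close their path by an arc in the face, along the gap that does not contain the third node. Since the third node is joined to $s$, the closed curve does not separate the two ends of the zipper. So the path has net crossing $1$ for the pair $(y_2,y_0)$, whose arc crosses the zipper, and $0$ for the other pairs. ∎

Away from the origin, $\phi_i=\sum_uq_i(u)\Gamma(u,\cdot)$, where $q_i$ is supported on the nodes and has total mass zero. The charges $q_i$ solve a nonsingular linear system with coefficients taken from $\Pi\Gamma\Pi$. So $\delta q_i=O(r^{-2})$, and likewise $\delta(\tau(G^\circ)/\tau(G))=O(r^{-2})$.

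Let $m_i$ be the limit of the dipole moment $\sum_uq_i(u)\,u$. The limit of $\phi_i(v)$ is $m_i\cdot v/(2\pi|v|^2)+O(|v|^{-2})$, and the differences of this error are $O(|v|^{-3})$. The first differences of $\Gamma(u,v)+\mathfrak a(u-v)$ vanish at $(0,0)$ by symmetry. Hence for $|v|\le r/2$,
$$\delta\phi_i(v)=\kappa\,m_i\cdot v+O\big(r^{-2}+|v|^2r^{-3}\big),$$
and the differences of this error are $O(r^{-2}|v|^{-2}+|v|r^{-3})$.

The zipper term at distance $t\le r/2$ therefore changes by
$$\frac{\kappa\,(m_1\wedge m_2)}{\pi t}+O\big(r^{-2}t^{-2}+r^{-3}\big).$$
For $t>r/2$ we have $\phi_i=O(r^{-1})$, with differences $O(r^{-2})$; near the boundary this follows from the gambler's ruin estimate. These terms contribute $O(r^{-2})$, as does the tail of the limiting sum. Thus
$$\delta Z^\circ[y_0y_2|y_1s]=W^\circ\,\frac{\kappa\log r}{\pi}+O(r^{-2}),\qquad W^\circ=(m_1\wedge m_2)\lim_{r\to\infty}\frac{\tau(G^\circ)}{\tau(G)} . \tag{6.4}$$
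The number $W^\circ$ is unchanged when the three nodes are cyclically permuted.

In $G'$, the dipole moment of a source is multiplied by $1/(1-\gamma_1)=\pi/2$. Since $(z_2-z_1)\wedge(z_3-z_1)=2$, we get $W'=\pi^2P_1/2$.

For $G''$, put $\hat\gamma_i=\gamma_i/(1-\gamma_i)$; these are the limiting eigenvalues of the Green's function of $G'$ on mean-zero functions on the nodes. In $G'$, the resistance between $z_3$ and $z_4$ tends to $\hat\gamma_1+\hat\gamma_2$, which is therefore the limit of $\tau(G'')/\tau(G')$. The source $\delta_{z_2}-\delta_{z_1}$ produces a potential difference $\hat\gamma_1-\hat\gamma_2$ between $z_3$ and $z_4$.

Take $(y_0,y_1,y_2)=(z_1,z_2,*)$, and note that $z_3-z_4=z_2-z_1$. Identifying $z_3$ with $z_4$ multiplies $m_1$ by $2\hat\gamma_2/(\hat\gamma_1+\hat\gamma_2)$, and it changes $m_2$ by a multiple of $m_1$. Hence
$$W''=2\hat\gamma_2W',\qquad \hat\gamma_2=\frac{4-\pi}{2(\pi-2)} .$$

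*Proof of Theorem 1.2.* By (6.1)–(6.4),
$$\delta n_3=(\log r)\,\delta n_4+O(r^{-2}),\qquad \delta n_2=3\hat\gamma_2(\log r)\,\delta n_4+O(r^{-2}).$$
Now $1+3\hat\gamma_2=\alpha_3$ and $\alpha_2+\alpha_3+\alpha_4=0$, and the four height probabilities add up to $1$. So for $a=2,3,4$,
$$\mathbb E\chi_a(0)=\alpha_a(\log r)\,\mathbb E\chi_1(0)+O(r^{-2}).$$
Proposition 5.2 with $n=1$ gives the same equation with $\nu_a(t)$ in place of $\alpha_a\log r$. Since $\mathbb E\chi_1(0)$ has exact order $r^{-2}$, we conclude that $\nu_a(t)=\alpha_a\log t+O(1)$.

Each $\psi_a$ therefore differs from the variable in Proposition 5.2 by a bounded multiple of $\psi_1$. The theorem follows for large $r$ by expanding the product, and it is trivial for bounded $r$. ∎

*Proof of Theorem 1.1.* The sites are $r$-separated with $r=c/\varepsilon$, for some $c>0$. For each $a_i\ne1$, substitute $\chi_{a_i}=\psi_{a_i}+\alpha_{a_i}(\log r)\psi_1$ and expand. By Theorem 1.2, the terms with fewer than $m$ logarithms are $O(\varepsilon^{2n}\log^{m-1}(1/\varepsilon))$. The remaining term is given by Proposition 6.1. All of the bounds are uniform in $\Lambda$, so the same argument applies to the infinite-volume measure. ∎
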